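\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\dot{\triangle}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{A lower bound on each component of a blowing-up solution of the 3D Navier--Stokes equations in $\dot H^{1/2}$ and $\dot B^{1/2}_{2,\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a smooth solution of the Navier--Stokes equations on $\R^3$ that blows up at time $T$, and let $\sigma$ be any unit vector. We prove that $\limsup_{t\to T^-}\|u(t)\cdot\sigma\|_{\dot H^{1/2}}\ge c$ for an absolute constant $c>0$, with no assumption on the other two components. This removes the logarithm from the bounds of Chemin, Gallagher, \& Zhang. The bound holds in the larger space $\dot B^{1/2}_{2,\infty}$ and at arbitrarily high frequencies, so continuity of one component in $\dot H^{1/2}$, whatever its size, prevents blowup. The proof combines level-set estimates for the vorticity with a new monotonicity formula for the energy in flat cylinders, which is obtained from a virial identity.
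\end{abstract}

\section{Introduction}

This paper concerns the size of a single component of the velocity near a singularity of the three-dimensional Navier--Stokes equations. For the full velocity, lower bounds near a first blowup time $T$ begin with Leray (1934). The bound
$$
\|u(t)\|_{\dot H^s}\ge c_s(T-t)^{-(2s-1)/4},\qquad 1/2<s<5/2,
$$
which has the rate dictated by scaling, is proved in Robinson, Sadowski, \& Silva (2012) for $s\ne3/2$. McCormick et al.\ (2016), among others, treated $s=3/2$. They call an estimate `strong' if it holds at all times and `weak' if it concerns an upper limit. In the scale-invariant case $s=1/2$ the norm is bounded below by the small data theory, and in fact it tends to infinity (Escauriaza, Seregin, \& \v Sver\'ak, 2003; Seregin, 2011).

Planar flows do not blow up, so one expects scale-invariant lower bounds to hold for each component $u\cdot\sigma$ separately. Such bounds cannot be read off from the local existence theory, since the other two components may be arbitrarily large. The problem goes back to Neustupa \& Penel (1999). The scale-invariant condition
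\begin{equation}\label{CZ}
\int_0^T\|u(t)\cdot\sigma\|_{\dot H^{1/2+2/p}}^p\,\rd t=\infty
\end{equation}
was obtained by Chemin \& Zhang (2016) for $4<p<6$, by Chemin, Zhang, \& Zhang (2017) for $4<p<\infty$, and by Han et al.\ (2019) for $2\le p<\infty$; see Luo, Yin, \& Zheng (2026) for a Besov version. In Lebesgue spaces the Prodi--Serrin condition on one component is known to give regularity in the subcritical range (Chae \& Wolf, 2021), and on the critical line with a Lorentz norm in time (Wang, Wu, \& Zhang, 2020).

The limiting case $p=\infty$ of (\ref{CZ}) was taken up by Chemin, Gallagher, \& Zhang (2019). They proved the logarithmically corrected bound
\begin{equation}\label{CGZ}
\sup_{t\le t'<T}\|u(t')\cdot\sigma\|_{\dot H^{1/2}}\ge c\,\log^{-1/2}\Big(\ee+\frac{\|u(t)\|_{L^2}^4}{T-t}\Big),
\end{equation}
and a constant lower bound in a norm that is logarithmically stronger than that of $\dot H^{1/2}$; see also Houamed (2019). These results leave open the possibility that one component of a blowing-up solution tends to zero in $\dot H^{1/2}$.

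We show that this cannot happen: there is an absolute constant $c>0$ for which the weak blowup estimate
\begin{equation}\label{intro1}
\limsup_{t\uparrow T}\|u(t)\cdot\sigma\|_{\dot H^{1/2}}\ge c
\end{equation}
holds for every unit vector $\sigma$. More precisely, we prove that the dyadic blocks of $u\cdot\sigma$ satisfy
\begin{equation}\label{intro2}
\limsup_{j\to\infty}\ \sup_{0\le t<T}2^{j/2}\|\loc_ju(t)\cdot\sigma\|_{L^2}\ge c.
\end{equation}
This gives (\ref{intro1}) in $\dot B^{1/2}_{2,\infty}$. It also gives criteria that involve no smallness: there is no blowup if one component is continuous in $\dot H^{1/2}$ up to time $T$, or lies in the Chemin--Lerner space $\widetilde L^\infty(0,T;\dot H^{1/2})$.

The logarithm in (\ref{CGZ}) comes from the failure of $\dot H^1(\R^2)$ to embed in $L^\infty$, which is met in the $L^2$ estimate for the horizontal derivatives of $u$. We do not use that estimate. Instead we take $\sigma=e_3$, suppose that $u_3$ is small, and show that a subcritical Morrey norm of $u$, defined using flat cylinders, cannot grow. There are two main ideas.

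First, a virial identity shows that a concentration of energy at a small scale has to extend, either horizontally or vertically. A monotonicity formula follows the horizontal extension out to a distance at which vertical diffusion dominates transport, where the Morrey norm cannot be attained. The concentration must therefore be part of a very long vertical column. Second, the equation for the vertical vorticity shows that a small $u_3$ cannot generate enough vorticity to fill such a column.

Several of the tools are borrowed. The $L^m$ estimate for the vertical vorticity with $m<2$, together with the use of the fractional regularity of its test function, is due to Chemin \& Zhang (2016). The one-dimensional backward heat kernel was used as an energy weight by Chae \& Wolf (2021). The radial test function in our virial identity is the one from the monotonicity formula for stationary varifolds (Allard, 1972), and Seregin \& \v Sver\'ak (2002) used a related identity to bound the local energy by the pressure.

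The blowup estimate is given first, in Section \ref{sec:blowup}. The bound on the Morrey norm on which it rests is proved in Sections \ref{sec:vort}--\ref{sec:morrey}.

\section{Preliminaries}\label{sec:prelim}

Here we fix notation, introduce the Morrey norm, and describe the normalisation used in the rest of the paper. We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$.

\subsection{Solutions and dyadic blocks}

We consider
$$
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad\nabla\cdot u=0,
$$
on $\R^3$, with $p=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$. Divergence-free data in $H^1$ give a maximal solution $u\in C([0,T);H^1)$. Its $L^2$ norm is non-increasing, and its $L^\infty$ norm is unbounded as $t\uparrow T$ if $T<\infty$ (Leray, 1934). We call a solution \emph{smooth} on a time interval if it is $C^1$ there with values in every $H^k$; the maximal solution is smooth on $(0,T)$. For a smooth solution and a weight $\Phi$ we have the local energy identity
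\begin{equation}\label{LE}
\frac{\rd}{\rd t}\int|u|^2\Phi+2\int|\nabla u|^2\Phi=\int|u|^2(\partial_t+\Delta)\Phi+\int(|u|^2+2p)\,u\cdot\nabla\Phi.
\end{equation}
Throughout, $x=(x_h,x_3)$, $\nabla_h=(\partial_1,\partial_2)$, and
$$
v=(u_1,u_2),\qquad w=u_3,\qquad\omega=\nabla\times u,\qquad\Pi=|u|^2+|p|.
$$

The blocks $\loc_j$ and cut-offs $\dot S_j$ are those of a radial homogeneous Littlewood--Paley decomposition (Bahouri, Chemin, \& Danchin, 2011), so that
$$
\|f\|_{\dot B^{1/2}_{2,\infty}}=\sup_j2^{j/2}\|\loc_jf\|_{L^2},\qquad\|f\|_{\dot H^{1/2}}^2\simeq\sum_j2^j\|\loc_jf\|_{L^2}^2.
$$

\subsection{An anisotropic Morrey norm}

We fix the exponents
$$
\beta=0.999,\qquad q=7.9.
$$
What matters is that $q<8$ and that $\beta$ is slightly less than $1$. Let $Z(a;H,z)$ be the cylinder $\{|x_h-a_h|<H,\ |x_3-a_3|<z\}$. For $0<\rho\le H$ set
$$
E(a,H,\rho,t)=\frac1{H\rho^\beta}\int_{Z(a;H,\rho)}|u(x,t)|^2\,\rd x,\qquad\|u(t)\|_*^2=\sup_{a\in\R^3,\ 0<\rho\le H}E(a,H,\rho,t).
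$$
Since $\|f(\cdot,x_3)\|_{L^4(\R^2)}^4\le4\|f\|_{L^6}^3\|\partial_3f\|_{L^2}\lesssim\|\nabla f\|_{L^2}^4$, we have
\begin{equation}\label{trace}
\int_{Z(a;H,z)}|f|^2\lesssim Hz\|\nabla f\|_{L^2}^2.
\end{equation}
Using this when $\rho\le1$, and $H\rho^\beta\ge1$ when $\rho\ge1$, gives $\|f\|_*\lesssim\|f\|_{H^1}$. In particular $\|u(t)\|_*$ is continuous in $t$.

If $\|u\|_*\le1$ then, covering a tall cylinder by short ones when $z>H$,
\begin{equation}\label{ucyl}
\int_{Z(a;H,z)}|u|^2\lesssim Hz\min(H,z)^{\beta-1}\qquad\text{for all }H,z>0.
\end{equation}
Also the integral of $|u|^2$ over any ball of radius $r$ is at most $r^{1+\beta}$, and so
\begin{equation}\label{heat}
\|\ee^{\ell^2\Delta}u\|_{L^\infty}+\ell\|\nabla\ee^{\ell^2\Delta}u\|_{L^\infty}\lesssim\ell^{\beta/2-1}\qquad\text{for all }\ell>0.
\end{equation}

\begin{lemma}\label{lem:bounded}
Let $u$ be smooth on $[0,t_1]$, with $\|\nabla u(0)\|_{H^2}\le1$ and $\|u(t)\|_*\le1$ for all $t$. Then $|u|+|\nabla u|\lesssim1$ on $\R^3\times[0,t_1]$.
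\end{lemma}

\begin{proof}
Let $U$ and $U_1$ be the suprema of $|u|$ and $|\nabla u|$. Apply Duhamel's formula on $[\max(t-\ell^2,0),t]$, with the Oseen kernel bound $\|\ee^{s\Delta}\mathbb P\nabla\cdot F\|_{L^\infty}\lesssim s^{-1/2}\|F\|_{L^\infty}$. By (\ref{heat}),
$$
U\le C(1+\ell^{\beta/2-1}+\ell U^2),\qquad U_1\le C(1+\ell^{\beta/2-2}+\ell UU_1).
$$
The choice $\ell=1/(2CU)$ gives $U\lesssim1+U^{1-\beta/2}$ and $U_1\lesssim1+U^{2-\beta/2}$.
\end{proof}

\subsection{Normalised solutions}

Let $0<\eps<1$. We say that a smooth solution on $[0,t_1]$ is \emph{$\eps$-normalised} if there is a length $R\ge1/\eps$ such that, for all $t\in[0,t_1]$,
\begin{itemize}
\item[(N1)] $\|u(t)\|_*\le1$;
\item[(N2)] $\|\loc_jw(t)\|_{L^2}\le\eps2^{-j/2}\max\{1,(2^jR)^{-1/20}\}$ for all $j\in\Z$;
\item[(N3)] $\|\nabla u(0)\|_{H^2}\le\eps$, $\|u(0)\|_{L^2}^2\le\eps R^{11/10}$, and $\|u(t)\|_*\le\eps$ if $t\le R^{3/2}$.
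\end{itemize}
Here (N1) is a bootstrap assumption and (N2) says that $w$ is small at lengths below $R$. Condition (N3) will be arranged by rescaling. It disposes of large scales and early times: since $3(1+\beta)/5>11/10$,
\begin{equation}\label{trivial}
E(a,H,\rho,t)\le\eps\qquad\text{unless}\qquad\rho\le R^{3/5}\ \text{ and }\ t\ge R^{3/2}.
\end{equation}

We write $o(1)$ for a quantity whose modulus is bounded by a function of $\eps$ alone that tends to zero with $\eps$. Such a bound is thus uniform over all $\eps$-normalised solutions, points, times, and lengths.

\begin{lemma}\label{lem:w}
Let $u$ be $\eps$-normalised and $0<\ell\le R$. Then at each time
\begin{equation}\label{wdual}
\Big|\int w\Delta\Psi\Big|\lesssim\eps\big(\ell^{1/2}\|\Delta\Psi\|_{L^2}+\ell^{-1/2}\|\nabla\Psi\|_{L^2}\big)
\end{equation}
for every $\Psi\in H^2$, and
\begin{equation}\label{wcyl}
\int_{Z(a;H,z)}w^2\lesssim\eps^2H\qquad\text{whenever }\min(H,z)\le R.
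\end{equation}
\end{lemma}

\begin{proof}
Let $w'$ be the sum of the blocks with $2^j\ell\ge1$, and $w''=w-w'$. By (N2) and Bernstein's inequality (in $x_h$ for the mixed norm),
$$
\|w'\|_{L^2}\lesssim\eps\ell^{1/2},\qquad\|\nabla w''\|_{L^2}+\|w''\|_{L^2_{x_3}L^\infty_{x_h}}\lesssim\sum_{2^j\ell<1}2^j\|\loc_jw\|_{L^2}\lesssim\eps\ell^{-1/2}.
$$
This gives (\ref{wdual}). For (\ref{wcyl}) take $\ell=\min(H,z)$, and estimate $w''$ by (\ref{trace}) if $z\le H$ and by the mixed norm if $z>H$.
\end{proof}

\section{Blowup estimates for one component in $\dot B^{1/2}_{2,\infty}$ and $\dot H^{1/2}$}\label{sec:blowup}

Proposition \ref{prop:main} below states that there is an absolute $\eps>0$ such that every $\eps$-normalised solution satisfies $\|u(t)\|_*\le1/2$. We take this for granted in the present section, and deduce the blowup estimates by rescaling.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $u\in C([0,T);H^1(\R^3))$ is a solution of the Navier--Stokes equations with finite maximal existence time $T$, then for every unit vector $\sigma$
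$$
\limsup_{j\to\infty}\ \sup_{0\le t<T}2^{j/2}\|\loc_ju(t)\cdot\sigma\|_{L^2}\ge c.
$$
\end{theorem}

\begin{proof}
Let $c=\eps$ be the constant of Proposition \ref{prop:main}, and suppose that the upper limit is less than $\eps$. After a rotation and a shift of the initial time, $\sigma=e_3$ and $u$ is smooth on $[0,T)$. There is a $J$ such that $\|\loc_jw(t)\|_{L^2}\le\eps2^{-j/2}$ for all $j\ge J$ and all $t$. For $j<J$ we have $\|\loc_jw(t)\|_{L^2}\le\|u(0)\|_{L^2}$. Hence the inequality in (N2) holds on $[0,T)$ with some small $R_0>0$ in place of $R$.

For $\mu$ a power of $2$ let $u^\mu(x,t)=\mu^{-1}u(x/\mu,t/\mu^2)$. This is a solution on $[0,\mu^2T)$, and it satisfies (N2) with $R=\mu R_0$. Moreover
$$
\|\nabla^ku^\mu(0)\|_{L^2}=\mu^{1/2-k}\|\nabla^ku(0)\|_{L^2},\qquad\|u^\mu(t)\|_*^2=\mu^{-\beta}\|u(t/\mu^2)\|_*^2,
$$
and $R^{3/2}/\mu^2\to0$ as $\mu\to\infty$. We can therefore fix $\mu$ so large that $R\ge1/\eps$ and (N3) holds.

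Now $u^\mu$ is $\eps$-normalised on any interval $[0,t_1]$ on which $\|u^\mu(t)\|_*\le1$, and so $\|u^\mu(t)\|_*\le1/2$ there. By continuity $\|u^\mu(t)\|_*\le1/2$ for all $t<\mu^2T$. Lemma \ref{lem:bounded} then shows that $u$ is bounded on $\R^3\times[0,T)$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main}, for every $f\in\dot H^{1/2}$,
\begin{equation}\label{dist}
\limsup_{t\uparrow T}\|u(t)\cdot\sigma-f\|_{\dot B^{1/2}_{2,\infty}}\ge c.
\end{equation}
In particular (\ref{intro1}) holds, and $u(t)\cdot\sigma$ has no limit in $\dot H^{1/2}$ as $t\uparrow T$. Furthermore
$$
\sum_j2^j\sup_{0\le t<T}\|\loc_ju(t)\cdot\sigma\|_{L^2}^2=\infty.
$$
\end{corollary}

\begin{proof}
Choose $j_k\to\infty$ and $t_k<T$ with $\liminf_k2^{j_k/2}\|\loc_{j_k}u(t_k)\cdot\sigma\|_{L^2}\ge c$. Since $u$ is bounded in $H^1$ on compact subsets of $[0,T)$, we must have $t_k\to T$. As $2^{j/2}\|\loc_jf\|_{L^2}\to0$, this proves (\ref{dist}). The sum diverges because its terms do not tend to zero.
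\end{proof}

From now on $u$ is an $\eps$-normalised solution, $\eps$ is small, and all times lie in $[0,t_1]$.

\section{Bounds for the vorticity}\label{sec:vort}

Assumption (N1) allows a vertical column of any length. In this section we show that such columns cannot be too long, by proving the following global bound.

\begin{proposition}\label{prop:Lq}
We have $\|u(t)\|_{L^q}+\|u(t)\|_{L^\infty}=o(1)$.
\end{proposition}

By (\ref{heat}), vorticity of size $\lambda$ must vary on the length $\lambda^{-d/2}$, where
$$
d=\frac4{4-\beta}.
$$
The next lemma shows that it is consequently damped at the rate $\lambda^d$.

\begin{lemma}\label{lem:damp}
Let $f=\omega_i$, $\lambda>0$, and $m\in\{9/7,2\}$. Set
$$
f_\lambda=\sgn(f)(|f|-\lambda)_+,\qquad F=\sgn(f)|f_\lambda|^{m/2},\qquad g=\sgn(f)|f_\lambda|^{m-1}.
$$
Then, for an absolute constant $c>0$,
\begin{equation}\label{damp}
\frac{\rd}{\rd t}\|F\|_{L^2}^2+c\|\nabla F\|_{L^2}^2+c\lambda^d\|F\|_{L^2}^2\le m\int(\omega\cdot\nabla u_i)\,g.
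\end{equation}
\end{lemma}

\begin{proof}
The function $f_\lambda$ has compact support in $x$. Multiply $\partial_tf+u\cdot\nabla f-\Delta f=\omega\cdot\nabla u_i$ by $mg$ and integrate. The transport term vanishes, and $-\int g\Delta f\gtrsim\|\nabla F\|_{L^2}^2$, as one sees by replacing $g$ with $f_\lambda\max(|f_\lambda|,\delta)^{m-2}$ and letting $\delta\to0$. It remains to show that $\lambda^d\|F\|_{L^2}^2\lesssim\|\nabla F\|_{L^2}^2$.

By (\ref{heat}) there is an $\ell\simeq\lambda^{-d/2}$ with $|\ee^{\ell^2\Delta}f|\le\lambda/2$. Fix $x$ with $s=f_\lambda(x)>0$, and let $\langle\cdot\rangle$ denote the average in $y$ against the kernel of $\ee^{\ell^2\Delta}$ centred at $x$. Then
$$
\langle f(x)-f(y)\rangle\ge s+\lambda/2.
$$
Let $G=\{y:f_\lambda(y)<s/2\}$ and $b(y)=s-f_\lambda(y)$. Off $G$ we have $f(x)-f(y)\le s/2$. On $G$ we have $b>s/2$, so $f(x)-f(y)\le2\lambda+b\le(1+4\lambda/s)b$. Hence
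$$
\langle b\mathbf 1_G\rangle\ge\frac{s(s+\lambda)}{2(s+4\lambda)}\ge\frac s8.
$$
On $G$ we also have $|F(x)-F(y)|^2\gtrsim b^m\gtrsim s^{m-1}b$. Therefore
$$
F(x)^2=s^m\lesssim\langle|F(x)-F(y)|^2\rangle.
$$
The case $f_\lambda(x)<0$ is symmetric. Integration in $x$ gives $\|F\|_{L^2}^2\lesssim\ell^2\|\nabla F\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Lq}]
Put $r=9/7+d=2.618\ldots$ and $n=dr=3.490\ldots$, and let $r'=1.617\ldots$ be the exponent conjugate to $r$. We shall use
\begin{equation}\label{exps}
2r'<n<18/5,\qquad r(2+\beta)/\beta<q.
\end{equation}
Define the finite quantities
$$
A=\sup_t\|\nabla_hu\|_{L^{r,\infty}}^r,\qquad B=\sup_t\|\nabla u\|_{L^{n,\infty}}^n,\qquad N=\sup_t\|\nabla w\|_{L^2}.
$$
Since $|\nabla u|\lesssim1$ by Lemma \ref{lem:bounded}, we have $\|\nabla u\|_{L^k}^k\lesssim B$ for $k=18/5$ and $k=4$, and $\|\nabla w\|_{L^r}^r\lesssim N^2$. By (N3), $\|\omega(0)\|_{L^k}^k\lesssim\eps^2$ for $k=r$ and $k=n$. We estimate $B$, $N$, and $A$ in turn.

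\emph{Estimate of $B$.} Since $\omega\cdot\nabla u=\omega_h\cdot\nabla_hu+\omega_3\partial_3u$, we have $|\omega\cdot\nabla u|\lesssim|\nabla_hu||\nabla u|$. Take $m=2$ in Lemma \ref{lem:damp}. The support of $g$ lies in $\{|\nabla u|\ge\lambda/2\}$, which we split into the sets where $|\nabla u|\simeq2^k\lambda$. By (\ref{exps}), the right-hand side of (\ref{damp}) is at most a constant times
$$
\sum_{k\ge0}(2^k\lambda)^2A^{1/r}\big(B(2^k\lambda)^{-n}\big)^{1/r'}\lesssim A^{1/r}B^{1/r'}\lambda^{2-n/r'}.
$$
We integrate (\ref{damp}) and use $d+n/r'=n$ to obtain
$$
\lambda^2|\{|\omega_i|>2\lambda\}|\le\|F\|_{L^2}^2\lesssim\lambda^{2-n}\big(\eps^2+A^{1/r}B^{1/r'}\big).
$$
The map $\omega\mapsto\nabla u$ is bounded on $L^{n,\infty}$. So $B\lesssim\eps^2+A^{1/r}B^{1/r'}$, and by Young's inequality
\begin{equation}\label{B}
B\lesssim\eps^2+A.
\end{equation}

\emph{Estimate of $N$.} We have $\partial_tw-\Delta w=-u\cdot\nabla w-\partial_3p$, where $\|u\cdot\nabla w\|_{L^2}\lesssim N$ and $\|\Delta p\|_{L^2}\lesssim\|\nabla u\|_{L^4}^2\lesssim B^{1/2}$. Thus for $j\ge0$
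$$
\|\loc_jw(t)\|_{L^2}\lesssim\|\loc_jw(0)\|_{L^2}+4^{-j}(N+B^{1/2}).
$$
Using this for $j>J\ge0$, and (N2) for $j\le J$, gives $N\lesssim\eps2^{J/2}+2^{-J}(N+B^{1/2})$. When $J$ exceeds an absolute constant the term in $N$ can be absorbed, and optimising over such $J$ yields
\begin{equation}\label{N}
N\lesssim\eps^{2/3}(1+B)^{1/6}.
\end{equation}

\emph{Estimate of $A$.} Take $f=\omega_3$ and $m=9/7$ in Lemma \ref{lem:damp}. Then $g=\sgn(F)|F|^{4/9}$, so
$$
\|g(\cdot+y)-g\|_{L^{9/2}}\lesssim\|F(\cdot+y)-F\|_{L^2}^{4/9}\le|y|^{4/9}\|\nabla F\|_{L^2}^{4/9},
$$
and hence
$$
\|g-\dot S_jg\|_{L^{9/2}}+2^{-j}\|\nabla\dot S_jg\|_{L^{9/2}}\lesssim2^{-4j/9}\|\nabla F\|_{L^2}^{4/9}.
$$
Since $\nabla\cdot\omega=0$,
$$
\int(\omega\cdot\nabla\loc_jw)g=\int(\omega\cdot\nabla\loc_jw)(g-\dot S_jg)-\int\loc_jw\;\omega\cdot\nabla\dot S_jg.
$$
H\"older's inequality with $\frac5{18}+\frac12+\frac29=1$ now gives
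$$
\Big|\int(\omega\cdot\nabla w)g\Big|\lesssim\|\omega\|_{L^{18/5}}\|\nabla F\|_{L^2}^{4/9}\sum_j2^{5j/9}\|\loc_jw\|_{L^2}\lesssim B^{5/18}(\eps+N)\|\nabla F\|_{L^2}^{4/9}.
$$
The sum over $j\le0$ was bounded using (N2) and $5/9>1/2+1/20$. We absorb $\|\nabla F\|_{L^2}$ by Young's inequality and integrate (\ref{damp}), to find
$$
\lambda^r|\{|\omega_3|>2\lambda\}|\le\lambda^d\|F\|_{L^2}^2\lesssim\eps^2+B^{5/14}(\eps+N)^{9/7}.
$$
On each horizontal plane $v$ has curl $\omega_3$ and divergence $-\partial_3w$, and the horizontal Riesz transforms are bounded on $L^{r,\infty}(\R^3)$. So, by (\ref{N}),
$$
A\lesssim\eps^2+N^2+B^{5/14}(\eps+N)^{9/7}\lesssim\eps^{6/7}(1+B)^{4/7}.
$$
With (\ref{B}) this gives first $B\lesssim1$, and then $A\lesssim\eps^{6/7}$.

\emph{Estimate of $u$.} The average of $|u|$ over a horizontal disc of radius $H$ is $\lesssim H^{-\beta/2}$. For $H\le1$ this holds because $|u|\lesssim1$. For $H\ge1$ it follows from (N1) with $\rho=1/H$, because $|\nabla u|\lesssim1$. If $\mathcal M$ is the horizontal maximal function of $|\nabla_hu|$, then
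$$
|u(x)|\lesssim H\mathcal M(x)+H^{-\beta/2}\qquad\text{for all }H>0.
$$
Optimising in $H$, as in Hedberg (1972), gives $|u|\lesssim\mathcal M^{\beta/(2+\beta)}$. Therefore $|\{|u|>\lambda\}|\lesssim A\lambda^{-r(2+\beta)/\beta}$. By (\ref{exps}) and $|u|\lesssim1$ we obtain $\|u\|_{L^q}^q\lesssim A=o(1)$. Since $|\nabla u|\lesssim1$, also $\|u\|_{L^\infty}=o(1)$.
\end{proof}

\section{Bounds for the energy flux}\label{sec:flux}

We now estimate the last term of (\ref{LE}). Roughly speaking, in a time $h^2$ energy travels a horizontal distance of at most $h^{1+\beta/2}$, and its vertical transport is negligible.

\begin{lemma}\label{lem:Pi}
If $0<h\le\rho\le H$ then at each time
$$
\int_{Z(a;H,\rho)}\Pi^2\lesssim h^\beta\int_{Z(a;3H,3\rho)}|\nabla u|^2+h^{\beta-2}H\rho^\beta.
$$
\end{lemma}

\begin{proof}
Write $Z_k=Z(a;kH,k\rho)$, and suppose that $u\not\equiv0$. The function $V=(h^{-2}-\Delta)^{-1}|u|^2$ is the convolution of $|u|^2$ with $\ee^{-|x|/h}/(4\pi|x|)$, so $0<V\lesssim h^\beta$ by (N1). For $g\in C_c^\infty$ an integration by parts gives $-\int g^2\Delta V/V\le\int|\nabla g|^2$. Thus
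$$
\int|u|^2g^2\lesssim h^\beta\int\frac{|u|^2}Vg^2\le h^\beta\int\big(|\nabla g|^2+h^{-2}g^2\big).
$$
Taking $g=\chi u_i$, where $\chi=1$ on $Z_2$ and $\chi$ is supported in $Z_3$, proves the required bound for $\int_{Z_2}|u|^4$.

Write $p=p_1+p_2$ with $p_1=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j\mathbf 1_{Z_2})$, so that $\int p_1^2\lesssim\int_{Z_2}|u|^4$. For $x\in Z_1$,
$$
|p_2(x)|\lesssim\sum_{r=2^k\rho,\ k\ge0}r^{-3}\int_{|y-x|<r}|u(y)|^2\,\rd y\lesssim\rho^{\beta-2}.
$$
If $r\le H$, the integral over $Z_1$ of the term with index $r$ is
$$
\lesssim\frac\rho r\int_{Z(a;2H,2r)}|u|^2\lesssim H\rho r^{\beta-1}.
$$
If $r>H$ it is $\lesssim H^2\rho r^{\beta-2}\le H\rho r^{\beta-1}$. Since $\beta<1$ we obtain $\int_{Z_1}|p_2|\lesssim H\rho^\beta$, and so $\int_{Z_1}p_2^2\lesssim\rho^{\beta-2}H\rho^\beta\le h^{\beta-2}H\rho^\beta$.
\end{proof}

\begin{lemma}\label{lem:flux}
Suppose that $0<h\le\rho\le\min(H,R)$ and $h^{1+\beta/2}\le H$. For every time interval $I$ of length at most $h^2$,
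$$
\int_I\int_{Z(a;H,\rho)}\Big(\frac{|u|}H+\frac{|w|}\rho\Big)\Pi\lesssim\Big(\frac{h^{1+\beta/2}}H+\frac{\eps h}\rho\Big)H\rho^\beta.
$$
\end{lemma}

\begin{proof}
Let $X$ be the supremum over $a$ of the left-hand side, and let $\delta\le2$ be the factor in brackets on the right. Put $W=H\rho^\beta$ and $D=\sup_a\int_I\int_{Z(a;H,\rho)}|\nabla u|^2$, which is finite. Lemma \ref{lem:Pi} and a covering give $\int_I\int_{Z(a;H,\rho)}\Pi^2\lesssim h^\beta(D+W)$. By the Cauchy--Schwarz inequality, (N1), and (\ref{wcyl}),
$$
X\lesssim h\Big(\frac{W^{1/2}}H+\frac{\eps H^{1/2}}\rho\Big)h^{\beta/2}(D+W)^{1/2}\le\delta W^{1/2}(D+W)^{1/2}.
$$
On the other hand, (\ref{LE}) with a cut-off adapted to $Z(a;H,\rho)$ gives $D\lesssim W+X$. Hence $D\lesssim W$ and $X\lesssim\delta W$.
\end{proof}

Fix a smooth non-increasing function $\phi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
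$$
\phi_H(x_h)=\frac1H\phi\Big(\frac{|x_h|}H\Big),\qquad\Gamma(s)=\frac{\ee^{-s^2/4}}{\sqrt{4\pi}},\qquad\Gamma_z(x_3)=\frac1z\Gamma\Big(\frac{x_3}z\Big).
$$
Our estimates on cylinders are uniform in the centre. By summing over vertical translates we can therefore apply them to integrals with Gaussian decay in $x_3$, and we do so without further comment. For example, if $\rho\le H$ then
\begin{equation}\label{equiv}
\Gamma(1)E(0,H,\rho,t)\le\rho^{1-\beta}\int|u(t)|^2\phi_H\Gamma_\rho\lesssim\sup_aE(a,2H,\rho,t).
\end{equation}

The first consequence of Lemma \ref{lem:flux} is that very wide cylinders contribute little to the Morrey norm.

\begin{corollary}\label{cor:wide}
For each integer $k\ge1$ there is a constant $C_k$ such that, for all $a$, $t$, and $\rho\le H$,
$$
E(a,H,\rho,t)\le Ck^{\beta-1}+C_k\Big(\frac{\rho+\rho^{1+\beta/2}}H+\eps\Big),
$$
where $C$ does not depend on $k$.
\end{corollary}

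\begin{proof}
Take $a=0$ and call the time $t_0$. Since $E\le1$ we may assume that the term in brackets is small, depending on $k$. By (\ref{trivial}) we may then also assume that $\rho\le R^{3/5}$ and $t_0\ge k^2\rho^2$.

Apply (\ref{LE}) on $[t_0-k^2\rho^2,t_0]$ with $\Phi=\phi_H\Gamma_{z(t)}$, where $z(t)^2=\rho^2+t_0-t$. At the initial time $k\rho\le z\le H$, so $\int|u|^2\Phi\lesssim(k\rho)^{\beta-1}$. Next, $(\partial_t+\Delta)\Phi=\Gamma_z\Delta_h\phi_H$, which contributes at most $Ck^2(\rho/H)^2\rho^{\beta-1}$. Finally, Lemma \ref{lem:flux} with $h=\rho$, used on $k^2$ consecutive intervals, bounds the flux term by $C_k(\rho^{1+\beta/2}/H+\eps)\rho^{\beta-1}$. The result follows from (\ref{equiv}).
\end{proof}

\section{A virial identity and a monotonicity formula}\label{sec:virial}

To reach narrower cylinders we let $H$ decrease in time in (\ref{LE}). This produces a term of order one each time $H$ is halved. In this section we show that this term is controlled by a quantity which hardly depends on the height of the cylinder. We work with cylinders centred at the origin, since (N1)--(N3) are invariant under translations.

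\subsection{The virial identity}

Let $\psi\in C_c^\infty(\R^2)$ be the radial function with $\nabla\psi(y)=\phi(|y|)y$, and put $\psi_H(x_h)=\psi(x_h/H)$. At radius $s$ the Hessian of $\psi$ has eigenvalues $\phi(s)+s\phi'(s)$ and $\phi(s)$, of which the first is the smaller. Since $-\partial_H\phi_H=H^{-2}(\phi+s\phi')$ at $s=|x_h|/H$, it follows that
\begin{equation}\label{convex}
-\partial_H\phi_H\,|v|^2\le\nabla_h^2\psi_H(v,v).
\end{equation}
Define
$$
Q(H,z,t)=\int\Gamma_z(x_3)\,\nabla_h^2\psi_H(v,v)\,\rd x.
$$

\begin{lemma}\label{lem:virial}
There are $C^1$ functions $P$ and $\mathcal R$ of $(H,z,t)$ such that
\begin{equation}\label{virial}
z\partial_zQ=\partial_tP+\mathcal R.
\end{equation}
If $\ell=\min(H,z)\le R$, they satisfy
$$
|P|+H|\partial_HP|\lesssim L,\qquad|\mathcal R|\lesssim L\Big(\frac1{\ell^2}+\frac{\ell^{\beta/2-1}}H\Big),
$$
where
$$
L=\eps Hz^{1/2}\ell^{-3/2}=\begin{cases}\eps H/z&z\le H,\\ \eps(z/H)^{1/2}&z\ge H.\end{cases}
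$$
\end{lemma}

\begin{proof}
Let $\Psi=\psi_H(x_h)\,x_3\Gamma_z(x_3)$, so that $\partial_3\Psi=-\psi_H\,z\partial_z\Gamma_z$. We test the equations with the divergence-free field $\varphi=(\nabla_h\partial_3\Psi,-\Delta_h\Psi)$:
$$
\frac{\rd}{\rd t}\int u\cdot\varphi=\int u\cdot\Delta\varphi+\int u_iu_j\partial_j\varphi_i.
$$
Since $\nabla_h\cdot v=-\partial_3w$, the linear terms involve only $w$:
$$
\int u\cdot\varphi=-\int w\Delta\Psi,\qquad\int u\cdot\Delta\varphi=-\int w\Delta^2\Psi.
$$
The nonlinear term is
$$
\int u_iu_j\partial_j\varphi_i=-z\partial_zQ+\mathcal N,\qquad\mathcal N=\int w\,v\cdot\nabla_h(\partial_3^2\Psi-\Delta_h\Psi)-\int w^2\partial_3\Delta_h\Psi.
$$
Thus (\ref{virial}) holds with $P=\int w\Delta\Psi$ and $\mathcal R=\mathcal N-\int w\Delta^2\Psi$.

Both $\Psi$ and $H\partial_H\Psi$ are fixed Schwartz functions of $(x_h/H,x_3/z)$, so their derivatives of order $k$ have $L^2$ norm $\lesssim\ell^{-k}Hz^{1/2}$. The bounds on $P$, $H\partial_HP$, and $\int w\Delta^2\Psi$ therefore follow from (\ref{wdual}). Each term in $\mathcal N$ contains a factor $w$ and three derivatives of $\Psi$, at least one of which is horizontal. So by (\ref{wcyl}) and (\ref{ucyl}),
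\[
|\mathcal N|\lesssim\frac1{H\ell^2}\,\eps H^{1/2}\,(Hz\ell^{\beta-1})^{1/2}=L\,\frac{\ell^{\beta/2-1}}H.\qedhere
\]
\end{proof}

\subsection{The monotonicity formula}

We have to choose how quickly the radius $H$ shrinks. It must outrun the horizontal flux of Lemma \ref{lem:flux}, yet move slowly enough for the term $\partial_tP$ in (\ref{virial}) to be negligible. Because $\eps$ is small, these requirements are just compatible. We set
$$
\Theta=\eps^{-1/20}\le R^{1/20}.
$$

\begin{proposition}\label{prop:mono}
Let $1\le\rho\le R^{3/5}$, $\rho\le H_0\le\Theta\rho^{1+\beta/2}$, and $t_0\ge R^{3/2}$. Define
$$
H(\tau)^2=H_0^2+\Theta^2\rho^{2+\beta}(\tau/\rho^2)^{5/4},\qquad0\le\tau\le\tau_1:=\rho^2/\Theta.
$$
Then
\begin{equation}\label{mono}
\Gamma(1)E(0,H_0,\rho,t_0)\le\rho^{1-\beta}\int_0^{\tau_1}Q\big(H(\tau),H(\tau),t_0-\tau\big)H'(\tau)\,\rd\tau+o(1).
\end{equation}
\end{proposition}

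\begin{proof}
Note that
\begin{equation}\label{Hbound}
\rho\le H(\tau)\le2\Theta\rho^{1+\beta/2}\le2R^{19/20}\le R.
\end{equation}
We apply (\ref{LE}) with $\Phi=\phi_{H(\tau)}\Gamma_\rho$, where $\tau=t_0-t$ ranges over $[0,\tau_1]$. Using (\ref{equiv}) and (\ref{convex}),
$$
\Gamma(1)\rho^{\beta-1}E(0,H_0,\rho,t_0)\le\int_0^{\tau_1}Q(H,\rho,t_0-\tau)H'\,\rd\tau+I_1+I_2+I_3+I_4,
$$
where
\begin{align*}
I_1&=\int|u|^2\Phi\,\Big|_{\tau=\tau_1},&I_2&=\iint|u|^2|\Delta\Phi|,\\
I_3&=2\iint\Pi\,|u\cdot\nabla\Phi|,&I_4&=\iint w^2|\partial_t\Phi|.
\end{align*}
We first show that each $I_k$ is $o(1)\rho^{\beta-1}$.

Since $H(\tau_1)\ge\Theta^{3/8}\rho^{1+\beta/2}$, Corollary \ref{cor:wide} and (\ref{equiv}) give $I_1=o(1)\rho^{\beta-1}$. By (N1), $I_2\lesssim\tau_1\rho^{-2}\rho^{\beta-1}=\Theta^{-1}\rho^{\beta-1}$.

For $I_3$ we split the range of $\tau$ into the intervals $[h^2/4,h^2]$ with $h=2^{-i}\tau_1^{1/2}$, $i\ge0$. On such an interval
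$$
H(\tau)\simeq H(h^2)\ge\Theta\rho^{1+\beta/2}(h/\rho)^{5/4}\ge h^{1+\beta/2}.
$$
Lemma \ref{lem:flux} therefore applies, and since $\beta/2>1/4$,
$$
I_3\lesssim\rho^{\beta-1}\sum_h\Big(\frac1\Theta\Big(\frac h\rho\Big)^{\beta/2-1/4}+\frac{\eps h}\rho\Big)\lesssim(\Theta^{-1}+\eps)\rho^{\beta-1}.
$$
Finally, by (\ref{wcyl}) and (\ref{Hbound}),
$$
I_4\lesssim\int_0^{\tau_1}\frac{\eps^2H'}{\rho H}\,\rd\tau\lesssim\eps^2\Theta\rho^{\beta/2-1}\le\eps^2\Theta\rho^{\beta-1}.
$$

It remains to replace $Q(H,\rho,\cdot)$ by $Q(H,H,\cdot)$. Integration of (\ref{virial}) in $z$ gives
\begin{equation}\label{swap}
Q(H,\rho,t)-Q(H,H,t)=-H\partial_tY(H,t)-\int_\rho^H\mathcal R\,\frac{\rd z}z,
\end{equation}
where $Y(H,t)=H^{-1}\int_\rho^HP\,\rd z/z$. By Lemma \ref{lem:virial} and (\ref{Hbound}),
$$
\int_\rho^H|\mathcal R|\,\frac{\rd z}z\lesssim\eps(H\rho^{-3}+\rho^{\beta/2-2})\lesssim\eps\Theta\rho^{\beta/2-2},\qquad|Y|+H|\partial_HY|\lesssim\frac\eps\rho.
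$$
So the integral of the last term in (\ref{swap}) against $H'\,\rd\tau$ is $O(\eps\Theta^2\rho^{\beta-1})$. For the other term put
$$
b(\tau)=HH'=\tfrac58\Theta^2\rho^\beta(\tau/\rho^2)^{1/4},
$$
and note that $H'/H\le1/\tau$. By the chain rule,
$$
-\int_0^{\tau_1}b\,\partial_tY\,\rd\tau=\int_0^{\tau_1}b\Big(\frac{\rd}{\rd\tau}\big[Y(H(\tau),t_0-\tau)\big]-H'\partial_HY\Big)\rd\tau.
$$
After an integration by parts, the modulus of this is bounded by a constant times
$$
\frac\eps\rho\Big(b(\tau_1)+\int_0^{\tau_1}\frac{b(\tau)}\tau\,\rd\tau\Big)\lesssim\eps\Theta^2\rho^{\beta-1}.
$$
Since $\eps\Theta^2=o(1)$, this proves (\ref{mono}).
\end{proof}

\section{The bound on the Morrey norm}\label{sec:morrey}

We use the virial identity once more, to pass from $Q(H,H,\cdot)$ in (\ref{mono}) to the energy in a very tall cylinder, where Proposition \ref{prop:Lq} applies. The height that we can reach depends on the length of the time interval over which we average. We therefore define
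$$
M(\theta)=\sup\ \rho^{-\theta}\int_IE(a,H,\rho,t)\,\rd t,\qquad\tfrac54\le\theta\le\theta_0:=2-\tfrac\beta2,
$$
with the supremum taken over $a\in\R^3$, $1\le\rho\le H$, and intervals $I\subset[0,t_1]$ of length at most $\rho^\theta$. Starting from the turnover time $\rho^{\theta_0}$, we shorten the interval in finitely many steps. Write
$$
\theta^+=\min(\theta+0.01,\theta_0).
$$

\begin{lemma}\label{lem:tall}
Let $5/4\le\theta\le\theta_0$. For $H\ge1$ put $\Lambda=H^{2\theta+2\beta-3}\ge H$, and define
$$
S(\theta)=\sup_{a\in\R^3,\ H\ge1,\ H^2\le t\le t_1}\ \frac1{H^\beta\Lambda}\int_{Z(a;H,\Lambda)}|u(t)|^2.
$$
Then $S(\theta_0)=o(1)$, and $S(\theta)\lesssim M(\theta^+)+o(1)$.
\end{lemma}

\begin{proof}
If $\theta=\theta_0$ then $H^2\Lambda=H^{3+\beta}$. By H\"older's inequality the quantity in the supremum is
$$
\lesssim H^{2-\beta-2(3+\beta)/q}\|u(t)\|_{L^q}^2.
$$
The exponent of $H$ is negative, so this is $o(1)$ by Proposition \ref{prop:Lq}.

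For general $\theta$, let $Z=Z(a;H,\Lambda)$, $Z'=Z(a;2H,2\Lambda)$, and $I=[t-H^{\theta^+},t]$. Integrate (\ref{LE}), with a cut-off between $Z$ and $Z'$, from $t'$ to $t$, and average over $t'\in I$. Since $\theta^+\le2$ this gives
$$
\int_Z|u(t)|^2\lesssim H^{-\theta^+}\int_I\int_{Z'}|u|^2+\frac1H\int_I\int_{Z'}|u|\Pi.
$$
We can cover $Z'$ by $O(\Lambda/H)$ cylinders $Z(a';H,H)$, so the first term is $\lesssim M(\theta^+)H^\beta\Lambda$. Since $\|\Pi\|_{L^{q/2}}\lesssim\|u\|_{L^q}^2$, the second is at most
$$
o(1)H^{\theta^+-1}(H^2\Lambda)^{1-3/q}=o(1)H^\beta\Lambda\,H^{1-\beta+\theta^+-3(2\theta+2\beta-1)/q}.
$$
The last exponent is at most $\theta+0.011-3(2\theta+0.998)/7.9$. This increases with $\theta$, and at $\theta_0=1.5005$ it equals $1.5115-1.5186\ldots<0$.
\end{proof}

\begin{lemma}\label{lem:M}
For $5/4\le\theta\le\theta_0$ we have $M(\theta)\lesssim S(\theta)+o(1)$.
\end{lemma}

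\begin{proof}
We estimate $\rho^{-\theta}\int_IE(0,H_0,\rho,t)\,\rd t$, where $1\le\rho\le H_0$ and $|I|\le\rho^\theta$. By (\ref{trivial}) we may assume that $\rho\le R^{3/5}$ and $I\subset[R^{3/2},t_1]$. By Corollary \ref{cor:wide} we may assume that $H_0\le\Theta\rho^{1+\beta/2}$.

Integrate (\ref{mono}) over $t_0\in I$, and use $H$ in place of $\tau$ as the variable of integration. The result is
\begin{equation}\label{avg}
\rho^{-\theta}\int_IE\,\rd t\lesssim\int_{H_0}^{H(\tau_1)}\Big(\frac\rho H\Big)^{1-\beta}|G(H)|\,\frac{\rd H}H+o(1),
\end{equation}
where
$$
G(H)=H^{2-\beta}\rho^{-\theta}\int_{I-\tau(H)}Q(H,H,t)\,\rd t.
$$
By (N1) we have $|G|\lesssim1$, so the range $H\ge\Theta\rho$ contributes $O(\Theta^{\beta-1})=o(1)$ to (\ref{avg}).

Now let $H\le\Theta\rho$. Then $H\le R^{13/20}$, and every $t\in I-\tau(H)$ satisfies $t\ge R^{3/2}-\rho^2\ge H^2$. With $\Lambda$ as in Lemma \ref{lem:tall},
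$$
Q(H,H,t)=Q(H,\Lambda,t)-\int_H^\Lambda(\partial_tP+\mathcal R)\,\frac{\rd z}z.
$$
Here $|Q(H,\Lambda,t)|\lesssim H^{\beta-2}S(\theta)$. For $z\ge H\ge1$, Lemma \ref{lem:virial} gives $|P|\lesssim L$ and $|\mathcal R|\lesssim LH^{-\theta_0}$, while
$$
\int_H^\Lambda L\,\frac{\rd z}z\lesssim\eps(\Lambda/H)^{1/2}=\eps H^{\theta+\beta-2}.
$$
Integration of $\partial_tP$ over $I-\tau(H)$ leaves only two boundary terms. Therefore
$$
|G(H)|\lesssim S(\theta)+\eps(H/\rho)^\theta+\eps H^{\theta-\theta_0}\lesssim S(\theta)+\eps\Theta^2.
$$
Since $\beta<1$, substituting this in (\ref{avg}) proves the lemma.
\end{proof}

We can now prove the bound that was used in Section \ref{sec:blowup}.

\begin{proposition}\label{prop:main}
There is an absolute constant $\eps>0$ such that every $\eps$-normalised solution satisfies $\|u(t)\|_*\le1/2$ for all $t\in[0,t_1]$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:tall} and \ref{lem:M} give $M(\theta_0)=o(1)$ and $M(\theta)\lesssim M(\theta^+)+o(1)$. After $26$ steps we obtain
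$$
M(5/4)=o(1).
$$

To remove the time average, suppose that $1\le\rho\le H$. By (\ref{trivial}) we may take $\rho\le R^{3/5}$ and $t\ge R^{3/2}$. Let $h=\rho^{5/8}$, so that $h^{1+\beta/2}\le\rho^{15/16}$. For $t'\in[t-h^2,t]$, the identity (\ref{LE}) with a cut-off and Lemma \ref{lem:flux} give
$$
E(a,H,\rho,t)\lesssim E(a,2H,2\rho,t')+(h/\rho)^2+\rho^{-1/16}+\eps.
$$
Averaging over $t'$,
$$
E(a,H,\rho,t)\lesssim M(5/4)+\rho^{-1/16}+\eps.
$$
So there is an absolute constant $\rho_0$ such that $E\le1/4$ whenever $\rho\ge\rho_0$ and $\eps$ is small enough.

For $\rho\le\rho_0$, Corollary \ref{cor:wide} provides an absolute constant $H_*$ such that $E\le1/4$ whenever $H\ge H_*$ and $\eps$ is small enough. In the remaining case $\rho\le H\le H_*$, Proposition \ref{prop:Lq} gives
\[
E(a,H,\rho,t)\lesssim H_*^{2-\beta}\|u(t)\|_{L^\infty}^2=o(1).\qedhere
\]
\end{proof}

\section{Conclusion}

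No component of a blowing-up solution can remain small in $\dot H^{1/2}$, or converge in that space. We have not shown that the upper limit in (\ref{intro1}) is infinite. That statement, the full one-component analogue of the theorem of Escauriaza, Seregin, \& \v Sver\'ak, remains open.

We also do not know whether $\dot H^{1/2}$ can be replaced by $L^3$ in (\ref{intro1}), a question closely related to the Prodi--Serrin condition on one component. If $w$ is only small in $L^3$, the bound on $P$ in Lemma \ref{lem:virial} loses a factor $(H/z)^{1/3}$ for $z\le H$, and Proposition \ref{prop:mono} has no room for such a loss.

\section*{References}

\parindent0pt\parskip5pt

W.K. Allard. On the first variation of a varifold. {\it Ann. of Math.} {\bf 95} (1972) 417--491.

H. Bahouri, J.-Y. Chemin, and R. Danchin. {\it Fourier analysis and nonlinear partial differential equations}. Springer (2011).

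D. Chae and J. Wolf. On the Serrin-type condition on one velocity component for the Navier--Stokes equations. {\it Arch. Ration. Mech. Anal.} {\bf 240} (2021) 1323--1347.

J.-Y. Chemin, I. Gallagher, and P. Zhang. Some remarks about the possible blow-up for the Navier--Stokes equations. {\it Comm. Partial Differential Equations} {\bf 44} (2019) 1387--1405.

J.-Y. Chemin and P. Zhang. On the critical one component regularity for 3-D Navier--Stokes system. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016) 131--167.

J.-Y. Chemin, P. Zhang, and Z. Zhang. On the critical one component regularity for 3-D Navier--Stokes system: general case. {\it Arch. Ration. Mech. Anal.} {\bf 224} (2017) 871--905.

L. Escauriaza, G. Seregin, and V. \v Sver\'ak. $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness. {\it Russian Math. Surveys} {\bf 58} (2003) 211--250.

B. Han, Z. Lei, D. Li, and N. Zhao. Sharp one component regularity for Navier--Stokes. {\it Arch. Ration. Mech. Anal.} {\bf 231} (2019) 939--970.

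L.I. Hedberg. On certain convolution inequalities. {\it Proc. Amer. Math. Soc.} {\bf 36} (1972) 505--510.

H. Houamed. About some possible blow-up conditions for the 3-D Navier--Stokes equations. arXiv:1904.12485 (2019).

J. Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. {\it Acta Math.} {\bf 63} (1934) 193--248.

W. Luo, Z. Yin, and P. Zheng. On the critical one components regularity for the 3-D Navier--Stokes system in $L^p_T(\dot B^{1/2+2/p}_{2,\infty})$ spaces. arXiv:2607.01587 (2026).

D.S. McCormick, E.J. Olson, J.C. Robinson, J.L. Rodrigo, A. Vidal-L\'opez, and Y. Zhou. Lower bounds on blowing-up solutions of the three-dimensional Navier--Stokes equations in $\dot H^{3/2}$, $\dot H^{5/2}$, and $\dot B^{5/2}_{2,1}$. {\it SIAM J. Math. Anal.} {\bf 48} (2016) 2119--2132.

J. Neustupa and P. Penel. Regularity of a suitable weak solution to the Navier--Stokes equations as a consequence of regularity of one velocity component. In {\it Applied nonlinear analysis}, Kluwer/Plenum (1999) 391--402.

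J.C. Robinson, W. Sadowski, and R.P. Silva. Lower bounds on blow up solutions of the three-dimensional Navier--Stokes equations in homogeneous Sobolev spaces. {\it J. Math. Phys.} {\bf 53} (2012) 115618.

G. Seregin. Necessary conditions of potential blow up for Navier--Stokes equations. arXiv:1101.1869 (2011).

G. Seregin and V. \v Sver\'ak. Navier--Stokes equations with lower bounds on the pressure. {\it Arch. Ration. Mech. Anal.} {\bf 163} (2002) 65--86.

W. Wang, D. Wu, and Z. Zhang. Scaling invariant Serrin criterion via one velocity component for the Navier--Stokes equations. arXiv:2005.11906 (2020).

\end{document}
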